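# Using Invalid Instruments for Free: Uniform Risk Reduction for a Scalar Target Parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is widely held that suspect moment conditions cannot uniformly improve the estimation of a scalar parameter. I show that they can. In a Gaussian regression with a random regressor, I construct an explicit average of the long and short regressions whose exact mean-squared error for that regressor's coefficient is below that of the long regression at every parameter value. The confounding is unrestricted and both error variances are unknown. The least squares coefficient turns out to be admissible if and only if there is at most one control. When the number of suspect moment conditions is proportional to the sample size, the improvement is of first order, does not require normality, and extends to smooth scalar targets in linear instrumental variables models. Without raising asymptotic risk anywhere, the estimator recovers 68% of the efficiency lost by including unnecessary controls. In the Gaussian model it has a first-order gain wherever any invariant estimator with this guarantee can have one. I also give a uniformly valid confidence interval that is never longer than the textbook interval and is sometimes shorter to first order.

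## 1 Introduction

A researcher who doubts an exclusion restriction can protect herself by including the suspect instruments as controls. The resulting "valid" estimator is unaffected by their invalidity, but it can be imprecise. DiTraglia (2016) proposes to trade this protection for precision, selecting or averaging moment conditions according to the asymptotic mean-squared error (AMSE) of a scalar target parameter. He stresses that the trade has a price: in his limit experiment, which has a fixed number of moment conditions, no procedure improves uniformly on the valid estimator. He leaves the case of many moment conditions open.

This paper shows that the price can be avoided, both in finite samples and with many moment conditions. The main result concerns a Gaussian regression with one random regressor of interest and $q$ suspect instruments, which may be arbitrarily weak and arbitrarily invalid. For $q\ge3$, a closed-form average of the long and short regressions has strictly smaller mean-squared error (MSE) than the long regression at every parameter value. A different estimator does the same for $q=2$, and no estimator does so for $q\le1$. In particular, in a normal linear regression on a constant and two or more jointly normal regressors, each least squares slope is inadmissible *on its own*. So is the fixed effects estimator of a single slope in a Gaussian panel.

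With proportionally many suspect instruments, as in a short panel, the gain survives in the limit. I derive the AMSE of the averaging estimator for a general linear instrumental variables (IV) model without assuming normality. It never exceeds that of the valid estimator. I then determine exactly where first-order gains are possible, and show that they can be turned into shorter confidence intervals.

The source of the improvement is an inequality. However invalid the instruments are, their direct effects can only *add* to the variation that they explain in the data. When they explain too little, this is evidence about the sampling error in the valid estimator. To use this evidence I assume identically distributed errors, including those of the first stage, and I average risk over the distribution of the regressor.

Work on scalar targets, from Bickel (1984) to Armstrong, Kline and Sun (2025), uses experiments in which the valid estimator is admissible and asks how best to allocate the unavoidable losses. The dominance results of Hansen (2016) and Cheng, Liao and Shi (2019) require a vector target. The closest predecessors of this paper are Brown (1990) and Spiess (2017). Brown shows that the least squares intercept is inadmissible when there are at least two normal regressors with *known* mean. Spiess improves on the least squares estimator of a treatment effect when treatment is *independent* of the controls, and he regards that independence as essential. In both cases the short regression is itself unbiased. Here its bias is unrestricted. Andrews and Mikusheva (2026) show that two-stage least squares (TSLS) is inadmissible by a different route, modifying it when the observed first stage is near zero.

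My estimator is close to the constrained maximum likelihood estimator for multivariate variance components (Amemiya, 1985; Anderson, Anderson and Olkin, 1986). Srivastava and Kubokawa (1999) and Kubokawa and Tsai (2006) prove dominance results for such estimators of an entire covariance matrix. This literature descends from Stein (1964), whose monotone likelihood ratio argument I also use. Dominance for a matrix does not imply dominance for one regression coefficient. Indeed, imposing a true cone restriction can worsen the estimate of a single linear function (Fernández, Rueda and Salvador, 1999).

Section 2 sets out the model, Section 3 gives the finite-sample results, and Section 4 treats many moment conditions and inference. All proofs are collected at the end.

## 2 Assumptions and Framework

### 2.1 Baseline and Suspect Moment Conditions

Let $Z$ be a non-random $n\times q$ matrix of rank $q$. Let $P$ be the projection onto its columns, and put $Q=I-P$ and $m=n-q$. The model is
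$$y=\beta x+Z\delta+\epsilon,\qquad x=Z\pi+v. \tag{1}$$

**Assumption 1 (Gaussian Model).** The pairs $(v_i,\epsilon_i)$ are iid $N(0,\operatorname{diag}(\sigma_v^2,\sigma^2))$, and $m\ge5$. The parameters $\beta\in\mathbb R$, $\pi,\delta\in\mathbb R^q$ and $\sigma,\sigma_v>0$ are all unknown.

The baseline moment condition $E[x'Q(y-\beta x)]=0$ always holds. The $q$ suspect conditions $E[Z'(y-\beta x)]=0$ hold only if $\delta=0$. If $Z$ consists of individual dummies, (1) is a panel model with arbitrary correlated effects. The dominance results extend to random $Z$ by conditioning.

### 2.2 Candidate Estimators

Define the $2\times2$ matrices $S=[x\;y]'Q[x\;y]$ and $B=[x\;y]'P[x\;y]$, and let
$$\widehat\beta(w)=\frac{S_{xy}+wB_{xy}}{S_{xx}+wB_{xx}},\qquad 0\le w\le1 .$$
The valid estimator $b=\widehat\beta(0)$ is the long regression coefficient. Its MSE is $\sigma^2/\{\sigma_v^2(m-2)\}$. The short regression coefficient is $\widehat\beta(1)$, and every $\widehat\beta(w)$ lies between the two. Equivalently, $\widehat\beta(w)$ averages $b$ with the TSLS estimator $B_{xy}/B_{xx}$, which uses the suspect instruments.

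Let $\ell_1\ge\ell_2$ be the roots of $\det\{B-\ell(B+S)\}=0$. These are the squared canonical correlations between $[x\;y]$ and $Z$. The statistic $n\ell_2$ is Sargan's over-identification statistic for the suspect conditions, minimized over $\beta$.

## 3 Uniform Dominance in Finite Samples

### 3.1 The Averaging Estimator

Let $q\ge3$ and fix $\lambda\in(0,1]$ with $\lambda<q-2$. Define
$$\ell^*=\frac{q-2-\lambda}{n},\qquad \ell^\circ=\min\{\ell^*,\lambda\ell_1\},$$
$$\widehat w=\frac{(1-\ell_1)(\ell^\circ-\ell_2)_+}{\ell_1-\ell^\circ+(1-\ell_1)(\ell^\circ-\ell_2)_+},\qquad \widehat\beta_A=\widehat\beta(\widehat w). \tag{2}$$

**Theorem 1 (Uniform Dominance).** *Under Assumption 1 with $q\ge3$, for every $(\beta,\pi,\delta,\sigma,\sigma_v)$,*
$$E(\widehat\beta_A-\beta)^2<E(b-\beta)^2 .$$

For $q\ge4$ the natural choice is $\lambda=1$. The rule then compares both squared canonical correlations with $(q-3)/n$. It uses the long regression if both are above this threshold, the short regression if both are below it, and an average otherwise. For $q=3$ one can take $\lambda=1/2$.

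### 3.2 When Is the Valid Estimator Admissible?

Call an estimator *equivariant* if replacing $y$ by $y+tx$ adds $t$ to it. Both $b$ and $\widehat\beta_A$ are equivariant.

**Theorem 2 (Admissibility).** *Under Assumption 1 and squared error loss:*

*(a) $b$ is admissible if and only if $q\le1$.*

*(b) $b$ is admissible among equivariant estimators if and only if $q\le2$.*

*For $q=2$, the estimator $(b+\widetilde\beta)/2$ has strictly smaller MSE than $b$ at every parameter value, where*
$$\widetilde\beta=\frac{(1-\psi_0)S_{xy}}{S_{xx}-\psi_0S_{xy}^2/S_{yy}},\qquad \psi_0=\frac{y'y}{y'Qy}\left(\frac1{2(n+1)}-\frac{y'Py}{y'y}\right)_+ .$$

A constant term counts as one column of $Z$. Thus the slope of a simple regression is admissible, and adding a single control makes it inadmissible.

## 4 Many Suspect Moment Conditions

### 4.1 The General Case

With $q$ fixed the improvement is of higher order, in agreement with DiTraglia's limit experiment. I now let $q$ grow with $n$, drop normality and allow endogenous regressors. The model is
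$$y=X\beta+Z\delta+\epsilon,\qquad [H\;X]=Z\Pi+[\widetilde H\;\widetilde X],$$
where $H$ contains the baseline instruments. Both $H$ and $X$ have a fixed number of columns. The target is $\mu=\mu(\beta)$. Model (1) is the case $H=X=x$.

**Assumption 2 (Many Moment Conditions).**

(a) The rows $(\widetilde h_i',\widetilde x_i',\epsilon_i)$ are iid from a fixed law with mean zero and finite sixth moments. Moreover $E\widetilde h_i\epsilon_i=0$, $\sigma^2=E\epsilon_i^2>0$, $E\widetilde h_i\widetilde h_i'$ is nonsingular, and $E\widetilde h_i\widetilde x_i'$ has full column rank.

(b) $q/n\to\kappa\in(0,1)$, and either the rows in (a) are normal or $\sum_i(P_{ii}-q/n)^2=o(n)$.

(c) $\|Z\Pi\|^2+\|Z\delta\|^2\le C_0n$ for a fixed constant $C_0$.

(d) $\beta$ is fixed, $\mu(\cdot)$ is twice continuously differentiable, and $\nabla\mu(\beta)\ne0$.

The leverage condition in (b) holds in any balanced panel. Part (c) only keeps the second moments of the data bounded. It does not make the mis-specification local.

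The valid estimator is TSLS with instruments $H$ and controls $Z$:
$$\widehat\beta_v=\widehat A'H'Qy/m,\qquad \widehat\mu_v=\mu(\widehat\beta_v),$$
$$\widehat A=m(H'QH)^{-1}H'QX\{X'QH(H'QH)^{-1}H'QX\}^{-1}.$$
To focus on $\mu$, form the single instrument $x^*=H\widehat A\nabla\mu(\widehat\beta_v)$ and the residual $y^*=y-X\widehat\beta_v$. Let $S^*$, $B^*$ and $\widehat\beta_A^*$ be the statistics of Sections 2 and 3 computed from $(x^*,y^*)$, with $\lambda=1$. The averaging estimator is
$$\widehat\mu_A=\widehat\mu_v+(S^*_{xx}/m)\,\widehat\beta^*_A .$$
In model (1) with $\mu=\beta$, this equals $\widehat\beta_A$.

Let $\mathbf a$ be the probability limit of $\widehat A\nabla\mu(\widehat\beta_v)$. Put $u_i=\mathbf a'\widetilde h_i$ and $\sigma_u^2=Eu_i^2$, and define
$$\omega^2=\frac{Eu_i^2\epsilon_i^2}{\sigma_u^2\sigma^2},\qquad \varsigma_n=\frac{\sigma\sigma_u}{\sqrt m},\qquad d_n=\sqrt{\frac{qn}m},$$
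$$\xi=E\left[\frac{H\mathbf a}{\sigma_u}\;\;\frac{y-X\beta}{\sigma}\right],\qquad \Gamma_n=\frac{\xi'\xi}{d_n}.$$
In model (1), $\xi=[Z\pi/\sigma_v\;\;Z\delta/\sigma]$. Let $\gamma_{1n}\ge\gamma_{2n}$ be the eigenvalues of $\Gamma_n$.

As in DiTraglia (2016), AMSE means the limit of trimmed MSE. It equals the second moment of the limit law of $(\widehat\mu-\mu)/\varsigma_n$. For a symmetric matrix $Y$, let $Y^+$ be $Y$ with its negative eigenvalues replaced by zero, and let $Y^-=Y^+-Y$. Let $W$ be a symmetric $2\times2$ matrix with independent entries $W_{11},W_{22}\sim N(0,2)$ and $W_{12}\sim N(0,1)$.

**Theorem 3 (First-Order Dominance).** *Under Assumption 2, the AMSE of $\widehat\mu_v$ is $(1-\kappa)\omega^2+\kappa$. The AMSE of $\widehat\mu_A$ is $(1-\kappa)\omega^2+\kappa\mathcal R$, with $\mathcal R$ as follows.*

*(a) If $\Gamma_n\to\Gamma$, then*
$$\mathcal R=E\big[\{(\Gamma+W)^+-\Gamma\}_{12}^2\big]<1 .$$
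*At $\Gamma=0$, $\mathcal R=\tfrac12-\tfrac{\sqrt2}8\approx0.32$.*

*(b) If $\gamma_{1n}\to\infty$, $\gamma_{2n}\to\gamma<\infty$, and the leading eigenvector of $\Gamma_n$ tends to $(\cos\theta,\sin\theta)'$, then*
$$\mathcal R=1-\tfrac14\sin^2(2\theta)\,E\big[(W_{11}^2-\gamma^2)\mathbf 1\{W_{11}<-\gamma\}\big].$$

*(c) If $\gamma_{2n}\to\infty$, then $\mathcal R=1$.*

*Consequently, for every $\zeta<\infty$,*
$$\limsup_{n\to\infty}\ \sup_{\Pi,\delta}\ E\min\{(\widehat\mu_A-\mu)^2/\varsigma_n^2,\ \zeta\}\le(1-\kappa)\omega^2+\kappa ,$$
*where the supremum is over the values allowed by Assumption 2(c).*

A researcher who knew that $\Pi$ and $\delta$ were zero would drop $Z$ and obtain AMSE $(1-\kappa)\omega^2$. The averaging estimator secures 68% of her gain without taking her risk. In a two-period Gaussian panel this is a 34% reduction in AMSE.

Part (b) covers instruments that are both strong and badly invalid. In a panel it applies when one individual trait drives both $x$ and $y$, so that $\delta$ is proportional to $\pi$. With two periods and normal errors the reduction is then up to 12.5%.

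The point of largest gain can also be moved to any preliminary fit.

**Corollary 1 (Preliminary Fits).** *Under Assumption 1 with $q\ge4$ and $\lambda=1$, let $\widehat x,\widehat y$ lie in the column space of $Z$ and be independent of $(v,\epsilon)$. Then $\widehat\beta_A$ computed from $(x-\widehat x,y-\widehat y)$ has strictly smaller MSE than $b$. Suppose in addition that $q/n\to\kappa\in(0,1)$, that $\beta,\sigma,\sigma_v$ are fixed, and that*
$$\|\widehat x-Ex\|^2+\|\widehat y-Ey\|^2=o_p(\sqrt n).$$
*Then its AMSE is that of Theorem 3(a) with $\Gamma=0$.*

This is the $n^{-1/4}$ accuracy familiar from Chernozhukov et al. (2018). Here it is needed only for the size of the gain. If the fit is poor, the estimator still beats least squares.

### 4.2 Where Are First-Order Gains Possible?

Theorem 3 gives $\mathcal R<1$ except in case (c), and in case (b) with $\sin2\theta=0$. These exceptions cannot be removed. Call an estimator *invariant* if it depends on the data only through $(B,S)$, so that it favors no particular direction for $Z\pi$ or $Z\delta$.

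**Theorem 4 (No Other Gains).** *Let Assumption 1 hold with $q/n\to\kappa\in(0,1)$. Let $\bar\beta_n$ be invariant estimators such that*
$$\limsup_{n\to\infty}\ \sup_{\beta,\pi,\delta,\sigma,\sigma_v}\ \frac{m\sigma_v^2}{\sigma^2}E(\bar\beta_n-\beta)^2\le1 .$$
*Along any parameter sequence in case (c) of Theorem 3, or in case (b) with $\sin2\theta=0$,*
$$\liminf_{n\to\infty}\ \frac{m\sigma_v^2}{\sigma^2}E(\bar\beta_n-\beta)^2\ge1 .$$

Strong instruments that are exactly valid have $\theta=0$. Among invariant procedures, therefore, strong suspect instruments can yield a costless first-order gain only when they are *invalid*.

### 4.3 Inference

Suppose that $\omega=1$, as under homoskedasticity. The textbook interval is $\widehat\mu_v\pm z\widehat\varsigma$, where $z=\Phi^{-1}(1-\alpha/2)$ and $\widehat\varsigma^{\,2}=S^*_{xx}S^*_{yy}/m^3$. Hwang and Peddada (1994) and Ketz and McCloskey (2025) improve confidence intervals by using known inequality restrictions. Here such a restriction is available without further assumptions.

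Let $k_0=(1,-1)'/\sqrt2$ and define
$$Y_n=\frac{m(S^*)^{-1/2}B^*(S^*)^{-1/2}-qI}{d_n},\qquad \widehat t=\frac12\sqrt{\frac qn}\,(-k_0'Y_nk_0)_+ .$$
Put $\eta^2=1-q/(2n)$, and for $t\ge0$ define $h(t)$ by
$$2\Phi\!\left(\frac{h(t)}\eta\right)-1=\Phi\!\left(\frac{z-t}\eta\right)-\Phi\!\left(\frac{-z-t}\eta\right). \tag{3}$$
Then $h(0)=z$, and $h(t)<z$ for $t>0$.

**Theorem 5 (Shorter Valid Intervals).** *Under Assumption 2 with $\omega=1$, the interval*
$$\widehat\mu_v+\widehat\varsigma\,\widehat t\ \pm\ \widehat\varsigma\,h(\widehat t)$$
*has asymptotic coverage at least $1-\alpha$, uniformly in $(\Pi,\delta)$. It is never longer than the textbook interval. If $k_0'\Gamma_nk_0$ has a finite limit, the expected ratio of the two lengths has a limit strictly below one.*

## 5 Conclusion

Suspect moment conditions can uniformly improve the estimation of a scalar parameter, with no bound on their mis-specification. The improvement is exact in the Gaussian regression model, and of first order in linear IV models with many suspect instruments. The results do not cover weak *baseline* instruments or error variances that depend on $Z$. Theorem 4 settles where first-order gains are possible, but I do not claim that those of Theorem 3 are the largest attainable.

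## Proofs

### Proof of Theorem 1

**Step 1: Coordinates.** Let $R=S_{yy}-b^2S_{xx}$ and
$$C=\begin{pmatrix}\sqrt{S_{xx}}&0\\ b\sqrt{S_{xx}}&\sqrt R\end{pmatrix},\qquad F=C^{-1}B(C')^{-1}.$$
Then $CC'=S$, and
$$F_{11}=\frac{B_{xx}}{S_{xx}},\qquad F_{12}=\frac{B_{xy}-bB_{xx}}{\sqrt{S_{xx}R}},\qquad F_{22}=\frac{B_{yy}-2bB_{xy}+b^2B_{xx}}R .$$
The eigenvalues of $F$ are $f_j=\ell_j/(1-\ell_j)$. Write its eigenvectors as $p_1=(c,s)'$ and $p_2=(-s,c)'$, where $c=\cos\vartheta$ and $s=\sin\vartheta$. Put
$$\Delta=f_1-f_2,\quad a=\frac{\ell^\circ}{1-\ell^\circ},\quad \psi=\frac{(a-f_2)_+}{1+a},\quad r=1-\psi,\quad \nu=c^2+rs^2 .$$
Note that $a$ is a nondecreasing function of $f_1$, that $a\le\lambda f_1$, and that $0\le\psi\le\ell^*$.

The weight (2) solves $(1+\widehat wf_2)/(1+\widehat wf_1)=r$. Hence $S+\widehat wB$ is proportional to $C(I-\psi p_2p_2')C'$, which gives
$$\widehat\beta_A=b+\sqrt{R/S_{xx}}\;G,\qquad G=\frac{\psi sc}{\nu}. \tag{4}$$

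**Step 2: An unbiased estimate of the risk difference.** Let $j=(0,1)'$. For $k\in\mathbb R^2$, let $\partial_k$ denote differentiation of a function of $F$ in the direction $jk'F+Fkj'$. The entries of $F$ displayed above show that, on functions of $F$,
$$\sqrt{R/S_{xx}}\,\frac{\partial}{\partial b}=-\partial_{(1,0)},\qquad 2R\frac{\partial}{\partial R}=-\partial_{(0,1)} .$$
First-order perturbation of the eigenvalues and eigenvectors gives
$$\partial_kf_1=2f_1s\,k'p_1,\qquad \partial_kf_2=2f_2c\,k'p_2,\qquad \partial_k\vartheta=\frac{f_1c\,k'p_1+f_2s\,k'p_2}{\Delta}. \tag{5}$$
As a function of $(\psi,\vartheta)$, $G$ has partial derivatives
$$G_\psi=\frac{sc}{\nu^2},\qquad G_\vartheta=\frac{\psi(c^2-rs^2)}{\nu^2}.$$

Write $\psi_i=\partial\psi/\partial f_i$. The quantities $f_1\psi_1$ and $f_2\psi_2$ are bounded. So is $\psi(f_1+f_2)/\Delta$, because $\psi\le\Delta$ and $f_2$ is bounded where $\psi>0$. Also $\nu\ge1-\ell^*$. Thus $G$, $\partial_{(1,0)}G$ and $\partial_{(0,1)}G$ are bounded. Moreover $G$ is locally Lipschitz off the set $\{\Delta=0\}$, and almost every path obtained by varying only $b$, or only $R$, avoids that set. This justifies the following integrations by parts.

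Given $x$, the variables $b\sim N(\beta,\sigma^2/S_{xx})$, $R\sim\sigma^2\chi^2_{m-1}$ and $B$ are independent. Conditionally on $x$ we therefore have the identities
$$E[(b-\beta)g]=\frac{\sigma^2}{S_{xx}}E\frac{\partial g}{\partial b},\qquad E[Rg]=\sigma^2E\Big[(m-1)g+2R\frac{\partial g}{\partial R}\Big].$$
Applying them to (4) yields
$$E(\widehat\beta_A-\beta)^2-E(b-\beta)^2=\sigma^2E\left[\frac{(m-1)G^2-2\partial_{(1,G)}G}{S_{xx}}\right]. \tag{6}$$

For $k=(1,G)'$ we have $k'p_1=c/\nu$ and $k'p_2=-rs/\nu$. By (5),
$$\partial_{(1,G)}G=\frac{2s^2c^2}{\nu^3}(f_1\psi_1-rf_2\psi_2)+\frac{\psi(c^2-rs^2)(f_1c^2-rf_2s^2)}{\nu^3\Delta}.$$
In the last term,
$$(c^2-rs^2)(f_1c^2-rf_2s^2)=\big(\sqrt{f_1}c^2-\sqrt{f_2}rs^2\big)^2-\big(\sqrt{f_1}-\sqrt{f_2}\big)^2rs^2c^2 .$$
Now use $(\sqrt{f_1}-\sqrt{f_2})^2\le\Delta$, $\psi_1\ge0$ and $\nu\le1$. The integrand in (6) is at most
$$\Omega\{(m-1)\psi^2+2\psi r+4rf_2\psi_2\}-2\Lambda,$$
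where
$$\Omega=\frac{s^2c^2}{S_{xx}\nu^3},\qquad \Lambda=\frac{\psi(\sqrt{f_1}c^2-\sqrt{f_2}rs^2)^2}{S_{xx}\nu^3\Delta}\ge0 .$$
The expression in braces equals $\mathbf 1\{f_2<a\}K(f_2)/(1+a)^2$, with
$$K(f)=(m-1)(a-f)^2+2(a-f)(1+f)-4f(1+f).$$
Steps 3 and 4 show that $E[\Omega\,\mathbf 1\{f_2<a\}K(f_2)/(1+a)^2]\le0$. It follows that
$$E(\widehat\beta_A-\beta)^2\le E(b-\beta)^2-2\sigma^2E\Lambda . \tag{7}$$
This proves the theorem, since $\Lambda>0$ with positive probability.

**Step 3: The conditional law of $f_2$.** The rows of $[x\;y]$ are independent and normal with a common covariance matrix $\Sigma$. Write $B=U'U$, where $U$ is the $q\times2$ matrix of coordinates of $P[x\;y]$ in an orthonormal basis. With $T=B+S$, the joint density of $(B,S)$ is proportional to
$$(\det B)^{(q-3)/2}(\det S)^{(m-3)/2}e^{-\operatorname{tr}(\Sigma^{-1}T)/2}L(B),$$
$$L(B)=\int\exp\operatorname{tr}\{\Sigma^{-1}(EU)'OU_0\}\,dO .$$
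Here $dO$ is Haar measure on the $q\times q$ orthogonal matrices, and $U_0$ is any $q\times 2$ matrix with $U_0'U_0=B$.

Diagonalizing $T^{-1/2}BT^{-1/2}$ gives vectors $t_1,t_2$ such that
$$B=\sum_i\ell_it_it_i',\qquad S=\sum_i(1-\ell_i)t_it_i' .$$
These vectors depend only on $T$ and a rotation angle. The Jacobian of this change of variables depends on $(\ell_1,\ell_2)$ only through the factor $\ell_1-\ell_2$. Given $(t_1,t_2,\ell_1)$, the density of $\ell_2$ on $(0,\ell_1)$ is therefore proportional to
$$\ell_2^{(q-3)/2}(1-\ell_2)^{(m-3)/2}(\ell_1-\ell_2)L .$$

Take the rows of $U_0$ to be $\sqrt{\ell_1}t_1'$, $\sqrt{\ell_2}t_2'$ and zeros. Then $L$ is a convex function of $\sqrt{\ell_2}$, and it is even by invariance of Haar measure. Hence **$L$ is nondecreasing in $\ell_2$**, whatever the parameters are.

Under the same conditioning $f_1$ and $a$ are constants. Since $Cp_i=\pm\sqrt{1-\ell_i}\,t_i$, the first coordinates $t_{1x},t_{2x}$ satisfy
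$$S_{xx}c^2=(1-\ell_1)t_{1x}^2,\qquad S_{xx}s^2=(1-\ell_2)t_{2x}^2 .$$
On $\{f_2<a\}$ we have $r(1-\ell_2)=1-\ell^\circ$, so $S_{xx}\nu$ is also constant there. Thus
$$\Omega=\frac{(S_{xx}c^2)(S_{xx}s^2)}{(S_{xx}\nu)^3}$$
is a nonnegative constant times $1-\ell_2$ on that set. After changing variables from $\ell_2$ to $f=f_2$, it remains to prove that
$$\int_0^aK(f)(f_1-f)\rho(f)L\,df\le0,\qquad \rho(f)=f^{(q-3)/2}(1+f)^{-(n+2)/2}. \tag{8}$$

**Step 4: Proof of (8).** Let $g(f)=(a-f)(f_1-f)$ and $A(f)=(q-1)(1+f)-nf$. Then $\{f(1+f)\rho\}'=A\rho/2$. The function $gf(1+f)\rho$ is nonnegative on $[0,a]$ and vanishes at both ends. Since $L$ is nondecreasing, integration by parts gives $\int_0^a\{gf(1+f)\rho\}'L\,df\le0$. That is,
$$\frac12\int_0^agA\rho L\,df\le\int_0^a\{(f_1-f)+(a-f)\}f(1+f)\rho L\,df .$$
Because $a-f\le\lambda(f_1-f)$, the right side is at most $(1+\lambda)\int_0^a(f_1-f)f(1+f)\rho L\,df$. The integral in (8) is consequently at most
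$$\int_0^ag\Big[(m-1)(a-f)+2(1+f)-\frac{2A(f)}{1+\lambda}\Big]\rho L\,df .$$
Finally, $n\ell^\circ\le q-2-\lambda$ implies
$$A(f)=(q-1-n\ell^\circ)(1+f)+n(1-\ell^\circ)(a-f)\ge(1+\lambda)(1+f)+m(a-f).$$
Since $2/(1+\lambda)\ge1$, the bracket is at most $-(a-f)\le0$. ∎

### Proof of Theorem 2

**Inadmissibility.** Theorem 1 covers $q\ge3$. For $q=2$, append to the data one independent observation with distribution $N((t,0)',\Sigma)$, together with a dummy control for it. The enlarged data satisfy Assumption 1 with three controls. They have the same $\beta$, $\sigma$, $\sigma_v$ and $S$. By Theorem 1 with $\lambda=1/2$, their averaging estimator has MSE at most that of $b$, for every $t$.

Let $t\to\infty$, holding the errors fixed. Then $f_1\to\infty$ and $f_2\to B_{yy}/S_{yy}$. The generalized eigenvector for $f_2$ tends in direction to $j=(0,1)'$. Also $\ell^\circ=1/\{2(n+1)\}$ eventually. Hence $\psi\to\psi_0$ and
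$$C(I-\psi p_2p_2')C'\to S-\psi_0Sjj'S/S_{yy}.$$
The estimator therefore tends almost surely to $\widetilde\beta$, which uses only the original data. By Fatou's lemma, $E(\widetilde\beta-\beta)^2\le E(b-\beta)^2$. The MSE of $(b+\widetilde\beta)/2$ is then below that of $b$ by at least $E(b-\widetilde\beta)^2/4>0$.

**Admissibility.** I use the energy argument of Brown (1971). Normalize $Z'Z=I$, and consider the submodel $\pi=0$, $\sigma=\sigma_v=1$. If $b+g$ has MSE no greater than that of $b$, then
$$Eg^2\le-2E[(b-\beta)g].$$
In particular $Eg^2$ is bounded. The likelihood $p$ satisfies
$$(\partial_\beta-x'Z\nabla_\delta)p=S_{xx}(b-\beta)p .$$
For smooth, compactly supported $\phi(\beta,\delta)$, put $J=\int\phi^2Eg^2\,d\beta\,d\delta$. Integration by parts in $(\beta,\delta)$ gives
$$J\le4\int\phi\,E\left[g\,\frac{\partial_\beta\phi-x'Z\nabla_\delta\phi}{S_{xx}}\right]d\beta\,d\delta .$$
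Here $Z'x\sim N(0,I)$ is independent of $S_{xx}\sim\chi^2_m$. By the Cauchy–Schwarz inequality,
$$J\le16\,E[S_{xx}^{-2}]\int\|\nabla\phi\|^2, \tag{9}$$
and $E[S_{xx}^{-2}]$ is finite because $m\ge5$.

In one or two dimensions there are functions $\phi$ equal to one on the unit ball with $\int\|\nabla\phi\|^2$ arbitrarily small. Take a smoothed linear cutoff in one dimension and a logarithmic cutoff in two. So for $q\le1$, (9) forces $Eg^2=0$ at some parameter value. Hence $g=0$ almost everywhere.

If $q=2$ and $b+g$ is equivariant, $Eg^2$ does not depend on $\beta$. Take $\phi=\phi_1(\beta)\phi_2(\delta)$, with $\int\phi_1^2=1$, $\int(\phi_1')^2\to0$, and $\phi_2$ a two-dimensional cutoff as above. The same conclusion follows. ∎

### Proof of Theorem 3

Let $\mathbf e$ be the $n\times2$ matrix with rows $e_i'=(u_i/\sigma_u,\epsilon_i/\sigma)$. These rows have identity covariance. Put
$$D=P-\frac qmQ=\frac nm\Big(P-\frac qnI\Big),\qquad W_n=\frac{\mathbf e'D\mathbf e}{d_n},\qquad N_n=\frac1{\sqrt n}\sum_ie_{i1}e_{i2}.$$
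Then $\operatorname{tr}D=0$, $\operatorname{tr}D^2=d_n^2$, $Q=(m/n)(I-D)$, and the eigenvalues of $D$ are bounded.

**Step 1: A central limit theorem.** I claim that $(N_n,W_n)\to_d(N,W)$, where $N\sim N(0,\omega^2)$ is independent of $W$.

For normal errors, rotate to an eigenbasis of $D$. Both statistics become sums of independent terms, and they are uncorrelated because $\operatorname{tr}D=0$. Lyapunov's theorem gives the claim.

Otherwise, the diagonal of $D$ contributes $o_p(1)$ to $W_n$ by Assumption 2(b). With $\chi_i=e_{i1}e_{i2}$, it suffices to consider
$$n^{-1/2}\Big[t\sum_i\chi_i+\sum_{i\ne l}D_{il}\,e_i'Ae_l\Big]$$
for a fixed scalar $t$ and a fixed symmetric matrix $A$. This expression is affine in each triple $(e_i,\chi_i)$. The coefficients are independent of that triple and have third absolute moments of order $n^{-3/2}$. Replace the triples one at a time by normal triples with the same covariance. A third-order Taylor expansion shows that the characteristic function changes by $O(n^{-1/2})$ in total.

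Now rotate to an eigenbasis of the off-diagonal part of $D$ and apply Lyapunov's theorem. The linear and quadratic parts are uncorrelated, so the variance is $t^2\omega^2+2\operatorname{tr}(A^2)d_n^2/n+o(1)$. This proves the claim.

**Step 2: Expansions.** Write $V=[H\;X\;y-X\beta]=\Xi+\widetilde V$, where $\Xi=EV$ and $Q\Xi=0$. A variance calculation shows that $\widetilde V'D\widetilde V=O_p(\sqrt n)$, and that $\widetilde V'Q\widetilde V/m$ is $\sqrt n$-consistent for the row covariance. The delta method gives
$$\frac{\widehat\mu_v-\mu}{\varsigma_n}=\frac{(\mathbf e'Q\mathbf e)_{12}}{\sqrt m}+o_p(1)=\sqrt{1-\kappa}\,N_n-\sqrt\kappa\,W_{n,12}+o_p(1). \tag{10}$$
This yields the AMSE of $\widehat\mu_v$. Also $\widehat\varsigma/\varsigma_n\to_p1$.

The matrix $S^*$ is diagonal by the first-order condition for $\widehat\beta_v$. We can write $\sqrt m\,[x^*\;y^*](S^*)^{-1/2}=V\widehat K$, where $\widehat K=K_0+O_p(n^{-1/2})$, $\Xi K_0=\xi$ and $\widetilde VK_0=\mathbf e$. Then $d_nY_n=\widehat K'V'DV\widehat K$. With $P_\Xi$ the projection onto the columns of $\Xi$,
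$$V'DV=(\Xi+P_\Xi\widetilde V)'(\Xi+P_\Xi\widetilde V)-\widetilde V'P_\Xi\widetilde V+\widetilde V'D\widetilde V .$$
Since $\|P_\Xi\widetilde V\|=O_p(1)$ and $\|\Xi\|=O(\sqrt n)$, the matrix $\widehat\xi=(\Xi+P_\Xi\widetilde V)\widehat K$ satisfies
$$Y_n=\frac{\widehat\xi'\widehat\xi}{d_n}+W_n+o_p(1),\qquad \|\widehat\xi-\xi\|=O_p(1). \tag{11}$$
In particular $Y_n^-=O_p(1)$.

Apply (4) to $(x^*,y^*)$. It gives $\widehat\mu_A-\widehat\mu_v=\widehat\varsigma\sqrt m\,G$, with $F=(qI+d_nY_n)/m$ and $a=\min\{f_1,(q-3)/(m+3)\}$. Let $y_1\ge y_2$ be the eigenvalues of $Y_n$ and $y_i^-=\max(-y_i,0)$. Then
$$\sqrt m\,\psi=\sqrt\kappa\,(y_2^--y_1^-)+o_p(1),\qquad \sqrt m\,G=-\sqrt\kappa\,(Y_n^-)_{12}+o_p(1).$$
Combining this with (10),
$$\frac{\widehat\mu_A-\mu}{\varsigma_n}=\sqrt{1-\kappa}\,N_n-\sqrt\kappa\,(W_n+Y_n^-)_{12}+o_p(1). \tag{12}$$

**Step 3: Case (a).** By (11), $Y_n=\Gamma+W_n+o_p(1)$. Since $W+(\Gamma+W)^-=(\Gamma+W)^+-\Gamma$, (12) gives the stated formula for $\mathcal R$.

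This formula depends only on $\Gamma$. To bound it, we may therefore work in the Gaussian model (1) with $\sigma=\sigma_v=1$ and $\Gamma_n=\Gamma$. There
$$m\Lambda\to_d\Lambda_\infty=\kappa\cos^2(2\vartheta)\,\frac{y_2^--y_1^-}{y_1-y_2},$$
where $y_1,y_2,\vartheta$ now refer to $\Gamma+W$. Multiply (7) by $m$ and apply Fatou's lemma to obtain
$$1-\kappa+\kappa\mathcal R+2E\Lambda_\infty\le1 .$$
Since $E\Lambda_\infty>0$, we have $\mathcal R<1$.

At $\Gamma=0$, the vector $\big((W_{11}+W_{22})/2,\ (W_{11}-W_{22})/2,\ W_{12}\big)$ is standard normal in $\mathbb R^3$. Let $\varrho$ be its length and $\varphi$ its angle from the first axis. The eigenvalues of $W$ are $\varrho(\cos\varphi\pm\sin\varphi)$. Half the eigenvalue gap of $W^+$ is therefore

- $\varrho\sin\varphi$ for $\varphi<\pi/4$,
- $\varrho(\sin\varphi+\cos\varphi)/2$ for $\pi/4\le\varphi\le3\pi/4$,
- zero otherwise.

The entry $(W^+)_{12}$ is this half-gap times the sine of an independent uniform angle. Since $E\varrho^2=3$ and $\varphi$ is independent of $\varrho$ with density $\frac12\sin\varphi$,
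$$\mathcal R=\frac34\left[\int_0^{\pi/4}\sin^3\varphi\,d\varphi+\frac14\int_{\pi/4}^{3\pi/4}(\sin\varphi+\cos\varphi)^2\sin\varphi\,d\varphi\right]=\frac12-\frac{\sqrt2}8 .$$

**Step 4: Cases (b) and (c).** By (11), $\widehat\xi/\sqrt{d_n}$ and $\xi/\sqrt{d_n}$ differ by $o_p(1)$. In case (c) it follows that $Y_n^-=0$ with probability tending to one, so $\mathcal R=1$.

In case (b), put $p=(-\sin\theta,\cos\theta)'$. The larger eigenvalue of $Y_n$ diverges. The smaller is $\gamma+p'W_np+o_p(1)$, and its eigenvector tends to $p$. Let $w=p'Wp\sim N(0,2)$. We can write $W_{12}=-w\sin\theta\cos\theta+w'$, with $w'$ centered and independent of $w$. Hence
$$(W_n+Y_n^-)_{12}\to_d-\max(w,-\gamma)\sin\theta\cos\theta+w' .$$
Taking second moments gives the stated value of $\mathcal R$, which is at most one.

Every parameter sequence has a subsequence that falls in one of the three cases. The uniform bound follows. ∎

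### Proof of Corollary 1

Given $(\widehat x,\widehat y)$, the pair $(x-\widehat x,y-\widehat y)$ satisfies Assumption 1 with the same $\beta$, errors and $S$. So Theorem 1 applies conditionally. The rate condition makes the corresponding $\Gamma_n$ tend to zero in probability. Apply Theorem 3(a) conditionally, along subsequences on which this convergence is almost sure. ∎

### Proof of Theorem 4

After a linear transformation of $(x,y)$ and of the estimator, we may assume that the given sequence has $\beta=0$ and $\sigma=\sigma_v=1$. In general, the law of $(B,S)$ depends only on the row covariance $\Sigma$ and on $M=(E[x\;y])'(E[x\;y])$. These range freely over the positive definite and positive semidefinite matrices, respectively, and $\beta=\Sigma_{12}/\Sigma_{11}$. The given sequence has $\Sigma=I$ and $M=d_n\Gamma_n$.

**Local alternatives.** Let $p_1,p_2$ be the eigenvectors of $\Gamma_n$, and let $J$ be the $2\times2$ matrix with zeros on the diagonal and ones off it. In case (c), put $J_n=J$ and $\varepsilon_n=0$. In case (b), put $\varepsilon_n=\gamma_{1n}^{-1/2}$ and $J_n=\pm(p_1p_2'+p_2p_1')$. Because $\sin2\theta=0$, the sign can be chosen so that $J_n\to J$. For fixed $h\in\mathbb R$ define
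$$\Sigma_{n,h}=I+m^{-1/2}(hJ_n-\varepsilon_np_2p_2'),\qquad M_{n,h}=d_n\Gamma_n-q(\Sigma_{n,h}-I).$$
For large $n$, $M_{n,h}$ is positive semidefinite. In case (c) this follows from $\gamma_{2n}\to\infty$, and in case (b) from $\gamma_{1n}\varepsilon_n\to\infty$. These alternatives have $\sqrt m\beta\to h$ and $\sigma,\sigma_v\to1$. They all share the original value of $M+q\Sigma$.

**The law of $B$.** I claim that when $\Sigma=I+O(n^{-1/2})$, the law of $B$ depends only on $M+q\Sigma$, up to $o(1)$ in total variation. Put $\Sigma_0=(1-n^{-1/3})I$ and $\Sigma_1=\Sigma-\Sigma_0$, which is positive definite for large $n$. Write $B=U'U$, rotated so that $EU$ vanishes outside its first two rows. Call this $2\times2$ block $A_0$.

Split the noise in $U$ into independent parts with row covariances $\Sigma_0$ and $\Sigma_1$. Given the second part, $B$ has the law indexed by $(A'A,\Sigma_0)$, where
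$$A=\begin{pmatrix}A_0+O_p(n^{-1/6})\\ \mathcal W^{1/2}\Sigma_1^{1/2}\end{pmatrix}$$
and $\mathcal W$ is a standard Wishart matrix with $q-2$ degrees of freedom. Since $\mathcal W^{1/2}=\sqrt q\,I+O_p(1)$, the matrix $A$ is within $O_p(n^{-1/6})$ of the matrix that stacks $A_0$ and $\sqrt q\,\Sigma_1^{1/2}$. Normal matrices with these two means, padded with zeros, and with row covariance $\Sigma_0$ are within $o_p(1)$ in total variation. Thus the law of $B$ is within $o(1)$ of the law indexed by $(M+q\Sigma-q\Sigma_0,\Sigma_0)$. This proves the claim.

**The limit experiment.** The matrices $B$ and $S$ are independent. For the purpose of weak convergence we may therefore hold the law of $B$ fixed. The log likelihood ratio of $S$ under alternative $h$ is $hm^{-1/2}S_{xy}-h^2/2+o_p(1)$.

Choose a subsequence that attains the lower limit in the theorem and along which $(\sqrt m\bar\beta_n,\ m^{-1/2}S_{xy})$ converges in distribution. By Le Cam's third lemma (van der Vaart, 1998, Theorem 6.6), $\sqrt m\bar\beta_n$ converges under each $h$ to the law of a single randomized estimator $t$ based on one $N(h,1)$ observation. Fatou's lemma gives $E_h(t-h)^2\le1$ for all $h$. The observation itself is an admissible estimator of $h$, so $E_0t^2=1$. A second application of Fatou's lemma completes the proof. ∎

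### Proof of Theorem 5

It suffices to consider subsequences along which $k_0'\Gamma_nk_0\to\gamma\in[0,\infty]$. If $\gamma=\infty$, (11) shows that $\widehat t=0$ with probability tending to one. The interval is then the textbook one, which has asymptotic coverage $1-\alpha$ by (10).

Suppose $\gamma<\infty$, and let $w=k_0'Wk_0\sim N(0,2)$. Then $\operatorname{Cov}(W_{12},w)=-1$. By (10) and (11), jointly,
$$\frac{\widehat\mu_v-\mu}{\widehat\varsigma}\to_d\frac{\sqrt\kappa}2w+\eta N',\qquad \widehat t\to_dt=\frac{\sqrt\kappa}2(-\gamma-w)_+ .$$
Here $\eta^2=1-\kappa/2$, and $N'$ is standard normal and independent of $w$.

Condition on $w$. If $t=0$, the two intervals coincide. If $t>0$, put $\tau=\sqrt\kappa\gamma/2\ge0$ and $U=\tau-\eta N'\sim N(\tau,\eta^2)$. The textbook interval covers when $|U+t|\le z$, and the new interval covers when $|U|\le h(t)$. Let
$$g(u)=\mathbf 1\{|u|\le h(t)\}-\mathbf 1\{|u+t|\le z\}.$$
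By (3), $E_0\,g(U)=0$, where the subscript is the value of $\tau$. Since $h(t)<z$, we have $g(u)\le0$ for $u\le z-t$ and $g(u)\ge0$ for $u>z-t$. The likelihood ratio $\mathcal L$ of $N(\tau,\eta^2)$ to $N(0,\eta^2)$ is nondecreasing. Hence
$$E_\tau\,g(U)=E_0\big[g(U)\{\mathcal L(U)-\mathcal L(z-t)\}\big]\ge0 .$$
The limiting coverage is thus at least that of the textbook interval.

The ratio of lengths is $h(\widehat t)/z\le1$. When $\gamma<\infty$ its expectation tends to $Eh(t)/z$, which is below one because $t>0$ with positive probability. ∎
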